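\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathrsfs,natbib,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\sH}{\mathscr H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Quasi-periodic horseshoe constellations]{On the co-orbital motion in the $N$-body problem: existence of quasi-periodic horseshoe constellations}
\author{Claude}
\date{Autonomous unpublished manuscript}

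\begin{abstract}
Saturn's moons Janus and Epimetheus share one orbit and trade lanes at each encounter. Numerical experiments suggest that this horseshoe motion survives when the pair is replaced by many bodies, but the existing theorems deal with two. We prove that such ``horseshoe constellations'' exist for any number $n\geq3$ of planets with small and nearly equal masses, in both the planar and the spatial Newtonian problem. Their initial conditions form a set of positive Lebesgue measure, made of Lagrangian invariant tori. For all time, every two planets are in mutual horseshoe libration and every planet visits each of $n$ lanes. Since no integrable model of the resonance is available, we build the semi-fast motion by induction on $n$, adding one fast pulse at a time. The secular non-degeneracy is then computed from the close encounters.
\end{abstract}

\maketitle

\section{Introduction}

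Bodies that revolve around a massive primary with the same mean period are called co-orbital. The best known pair of comparable masses is formed by Janus and Epimetheus. These moons occupy two neighbouring lanes around Saturn. The inner one gains on the outer one, and each encounter ends with an exchange of lanes instead of an overtaking. The difference of their mean longitudes thus librates around $180^\circ$ with a very large amplitude, and in a rotating frame their paths look like horseshoes.

Whether such a motion can last is an old question. \citet{DM} gave a heuristic estimate of its lifetime, while the integrations of \citet{CHH} found it much more durable. Perpetual horseshoe motions were constructed by \citet{NPR}, who obtained two-dimensional elliptic tori near the $L_3$-separatrix of the planar three-body problem. They listed Lagrangian tori and the spatial problem among their prospects. In the same planar problem, \citet{CPY} obtained four-dimensional tori.

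The study of more than two co-orbital bodies goes back to \citet{Max}. Its rigorous part is mainly concerned with relative equilibria and their linear stability \citep[see][]{Moe}. Oscillations around these equilibria were explored numerically by \citet{SY} and \citet{VM}. More recently, \citet{Ray} observed in numerical experiments that many planets of equal masses can share an orbit for very long times, each performing horseshoe exchanges with its neighbours. They named these systems horseshoe constellations. To our knowledge, it has not been proved that three or more planets can move in this way forever. The theorem of \citet{Arn}, extended to any number of planets by \citet{Fej} and \citet{CP}, does not apply, because it needs separated semi-major axes.

The aim of this paper is to prove the counterpart of that theorem for horseshoe constellations. For every $n\geq 3$, and for small and nearly equal masses, we find a set of positive measure of quasi-periodic constellations in the spatial $(1+n)$-body problem. The precise statement is Theorem \ref{th:main}, at the end of Section \ref{sec:setting}.

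Two obstacles have to be removed. The first concerns the semi-fast dynamics, which is that of $n$ particles on a circle. For $n=2$ it is integrable, and the works on two bodies rest on this fact. For $n\geq3$ there is no such model. We use the exchange of velocities between equal masses, familiar from Newton's cradle and from the gas of hard rods \citep{Jep}. A very fast particle sent into a ring of $n-1$ slow ones behaves like a pulse which runs through them. Its encounters are violent, yet its return map is close to the identity in an analytic norm. An invariant torus for $n-1$ particles therefore produces one for $n$ particles, and triple encounters never occur. KAM theory was applied to repelling particles at high energy by \citet{RT}, for choreographic motions of a different kind.

The second obstacle is the non-degeneracy in the $2n$ secular directions, along a torus which is not explicit. When the pulse is fast, the secular Hamiltonian is dominated by the closest encounters. These are described by Hill's approximation \citep[see][]{HP,Nam} and can be computed. The pulse also makes the torus invariant under cyclic relabelling of the planets. As in the analysis of periodic chains by \citet{Rin}, this symmetry diagonalizes the problem and removes the resonances. The degeneracy due to rotations is treated by adding first integrals to the Hamiltonian, an idea of Herman \citep[see][]{Fej}.

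Section \ref{sec:setting} sets up the problem. Section \ref{sec:not} fixes the notations and states the classical results that we use. The reduction to a normal form is described in Section \ref{sec:red}, and KAM theory is applied to it in Section \ref{sec:KAM}. Section \ref{sec:comments} contains some comments. The statements of Section \ref{sec:red} are proved in Appendix \ref{sec:proofs}.

\section{Horseshoe constellations in the planetary problem}\label{sec:setting}

\subsection{Canonical heliocentric coordinates}
Let $n$ planets of masses $\eps m_1,\dots,\eps m_n$ move around a star of mass $1$, with gravitational constant $1$. Let $\mathbf r_j\in\RR^3$ be their heliocentric positions and $\eps\tilde{\mathbf r}_j$ their barycentric momenta. After division by $\eps$, the Hamiltonian is
\begin{equation}\label{eq:H}
H=\sum_j\Big(\frac{|\tilde{\mathbf r}_j|^2}{2m_j}-\frac{m_j}{|\mathbf r_j|}\Big)-\eps W,
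\qquad
W=\sum_{i<j}\frac{m_im_j}{|\mathbf r_i-\mathbf r_j|}-\frac12\Big|\sum_j\tilde{\mathbf r}_j\Big|^2 .
\end{equation}
It preserves the angular momentum $\mathbf C=(C_1,C_2,C_3)=\sum_j\mathbf r_j\times\tilde{\mathbf r}_j$.

\subsection{Poincar\'e complex variables}
Let $a_j,e_j,\iota_j,\lambda_j,\varpi_j,\Omega_j$ be the semi-major axis, eccentricity, inclination, mean longitude, longitude of the pericenter and longitude of the node for the $j$-th Kepler problem in \eqref{eq:H}. We use the canonical variables $(\Lambda_j,\lambda_j,x_j,y_j)$, where
\[
\Lambda_j=m_j\sqrt{a_j},\quad
x_j=\sqrt{\Lambda_j\big(1-(1-e_j^2)^{1/2}\big)}\,e^{\ii\varpi_j},\quad
y_j=\sqrt{(\Lambda_j-|x_j|^2)(1-\cos\iota_j)}\,e^{\ii\Omega_j}.
\]
We put $X_j=(x_j,y_j)$ and $X=(x,y)\in\CC^{2n}$. The Keplerian part is $-\sum m_j^3/(2\Lambda_j^2)$, and
\begin{equation}\label{eq:C}
C_3=\sum_j\Lambda_j-|X|^2,\qquad C_1+\ii C_2=-\ii\sum_j y_j\sqrt{2\Lambda_j-2|x_j|^2-|y_j|^2}.
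\end{equation}
The Hamiltonian is invariant under the rotations $(\lambda_j,X)\mapsto(\lambda_j+t,e^{\ii t}X)$ and under the reflection $y\mapsto-y$.

\subsection{The 1:1 resonance and the semi-fast dynamics}
Near the exact resonance $a_1=\dots=a_n=1$, we set
\begin{equation}\label{eq:scale}
\eps=3\delta^2,\qquad \Lambda_j=m_j-\delta p_j,\qquad\lambda_j=\theta_j,\qquad X=\sqrt\delta\,w .
\end{equation}
We divide the symplectic form by $-\delta$ and the Hamiltonian by $-3\delta^2$, so that the new time is $3\delta t$. Up to a constant, the Hamiltonian becomes
\begin{equation}\label{eq:scaled}
\frac1{3\delta}\sum_jp_j+\sH_m(p,\theta)+O(\sqrt\delta),
\end{equation}
where
\[
\sH_m=\sum_j\frac{p_j^2}{2m_j}+\sum_{i<j}m_im_jV(\theta_j-\theta_i),\qquad
V(\theta)=\frac1{2|\sin(\theta/2)|}-\cos\theta .
\]
The first term of \eqref{eq:scaled} generates the fast rotation $\theta_j\mapsto\theta_j+t$. The semi-fast Hamiltonian $\sH_m$, which is the model of \citet{SY}, describes particles on a circle that cannot cross. Its configuration space is
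\[
\mathcal C_n=\{\theta_1<\dots<\theta_n<\theta_1+2\pi\}\big/\,2\pi\ZZ(1,\dots,1).
\]
Indices are extended by $p_{j+n}=p_j$ and $\theta_{j+n}=\theta_j+2\pi$, and the differences $\theta_{j+1}-\theta_j$ are called gaps. When all $m_j$ equal $1$, we write $\sH^{(n)}$ for $\sH_m$. This Hamiltonian is invariant under the relabelling $\sigma:j\mapsto j+1$.

\subsection{Lagrangian tori for the full Hamiltonian in the horseshoe domain}

\begin{theorem}\label{th:main}
Let $n\geq3$ and $0<\eta<1/2$. There exist a neighbourhood $\cM$ of $(1,\dots,1)$, constants $C,T>0$, and real numbers $c_1,\dots,c_n$ at mutual distances at least $1$, with the following property.

For every $m\in\cM$ there is $\eps_*>0$ such that, for $0<\eps<\eps_*$, the Hamiltonian \eqref{eq:H} has an invariant set of positive Lebesgue measure. This set is a union of analytic Lagrangian tori of dimension $3n$, on each of which the flow is linear. Every trajectory in it satisfies:
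\begin{enumerate}
\item[(i)] For all $t\in\RR$ and all $j$,
\[
|a_j-1|\leq C\sqrt\eps,\qquad e_j+\iota_j\leq C\eps^{1/4},\qquad \lambda_{j+1}-\lambda_j\geq1/C,
\]
where $\lambda_{n+1}=\lambda_1+2\pi$.
\item[(ii)] In every time interval of length $T/\sqrt\eps$, and for all $i<j$, the angle $\lambda_j-\lambda_i\in(0,2\pi)$ takes a value below $\eta$ and a value above $2\pi-\eta$.
\item[(iii)] In every such interval, each planet spends a fraction at least $1/n-\eta$ of the time in each of the $n$ lanes $|a-1-c_k\sqrt\eps|<\eta\sqrt\eps$.
\end{enumerate}
The same holds in the planar problem, with tori of dimension $2n$.
\end{theorem}

By (i), the planets share one orbit and never overtake one another. By (ii), each pair is in horseshoe libration. By (iii), the planets keep exchanging their lanes.

\section{Notations}\label{sec:not}

We write $\TT=\RR/2\pi\ZZ$, and $\avg{\cdot}$ denotes the average over a torus. The complex $s$-neighbourhood of $\{0\}\times\TT^d$ in the variables $(I,\varphi)$ is denoted by $D_s$. Analyticity in $X$ means analyticity in its real and imaginary parts.

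\subsection{KAM tori}
A \emph{quasi-periodic torus} of an analytic Hamiltonian is an analytic Lagrangian invariant torus on which the flow is analytically conjugated to a linear flow with Diophantine frequency $\omega$. It is enough to produce an immersion $K$ with these properties. Indeed, $K(\varphi)=K(\varphi')$ implies $K(\cdot+\varphi-\varphi')=K$ by density of the orbits, so $K$ embeds a finite quotient of the torus.

The flow of a first integral preserves such a torus and acts on it by translations. The reason is that the integral is constant on the torus, so that its vector field is tangent and commutes with a minimal flow.

By the Lagrangian neighbourhood theorem \citep{Wei}, there is an analytic symplectic chart in which the Hamiltonian is
\[
\text{const}+\omega\cdot I+\tfrac12I\cdot Q(\varphi)I+O(|I|^3).
\]
If a compact group of symplectic symmetries acts on the torus by translations, the chart can be chosen \emph{equivariant}, meaning that the group acts by translations of $\varphi$ alone. It can also be chosen to depend continuously on parameters.

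The matrix $Q=\avg{Q(\cdot)}$ is the \emph{twist}, and we speak of a \emph{KAM torus} when it is invertible. Along the torus, a variation $I_0$ of the actions produces a variation $tQI_0+O(1)$ of the angles. Hence:
\begin{equation}\label{eq:crit}
\begin{array}{c}
\text{the twist is invertible if and only if every bounded solution}\\
\text{of the variational equation is tangent to the torus.}
\end{array}
\end{equation}
The same definitions and criterion apply to symplectic maps.

\subsection{Classical results}
The first statement is the theorem of \citet{Kol}. The estimates of \citet{BGGS} and \citet{Chi} are polynomial in the data, and we only record this fact.

\begin{theorem}[Flows]\label{th:K}
For every $d$ and $\tau\geq d$ there is $b>0$ with the following property. Let $L\geq2$ and $1/L\leq s\leq1$. Let $H_0=\omega\cdot I+O(|I|^2)$ be real analytic and bounded by $L$ on $D_s$, with twist $Q$. Assume that $|Q^{-1}|\leq L$ and that $|k\cdot\omega|\geq L^{-1}|k|^{-\tau}$ for $k\in\ZZ^d\setminus\{0\}$.

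If $H$ is real analytic and $\mu=\sup_{D_s}|H-H_0|\leq L^{-b}$, there is a symplectic map $\Phi$ on $D_{s/2}$, $L^b\mu$-close to the identity, such that $H\circ\Phi=\mathrm{const}+\omega\cdot I+O(|I|^2)$. The new twist is invertible and $L^b\mu$-close to $Q$. If $H$ depends analytically on parameters, so does $\Phi$.
\end{theorem}

The version for maps is due to \citet{LGJV}. The polynomial dependence is made explicit by \citet[Section 2]{FHL}.

\begin{theorem}[Maps]\label{th:Kmap}
With $b,L,s$ as above, let $g$ be a real analytic exact symplectic map, homotopic to the identity and bounded by $L$ on $D_s$. Assume that it is $\mu$-close there, with $\mu\leq L^{-b}$, to a symplectic map
\[
(I,\varphi)\mapsto(I,\varphi+\alpha+S_0(\varphi)I)+O(|I|^2)
\]
such that $|\avg{S_0}^{-1}|\leq L$ and $|e^{\ii k\cdot\alpha}-1|\geq L^{-1}|k|^{-\tau}$ for $k\neq0$.

Then $g$ has a KAM torus $K$, with $g\circ K=K(\cdot+\alpha)$. In a symplectic frame whose first $d$ vectors are the columns of $DK$, the differential of $g$ along $K$ is $\left(\begin{smallmatrix}1&S\\0&1\end{smallmatrix}\right)$. On the strip of width $s/2$, the embedding, the frame and $S$ are $L^b\mu$-close to $\varphi\mapsto(0,\varphi)$, to a constant frame and to $S_0$.
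\end{theorem}

The next result is due to \citet{Nei} and \citet{BG}; see also \citet{GV}. We write $\mathsf X_F$ for the Hamiltonian vector field of $F$.

\begin{theorem}[Interpolation]\label{th:interp}
Let $g$ be real analytic and exact symplectic on a fixed domain $D_s$, with $g-\id=O(h)$ as $h\to0$. There is a real analytic Hamiltonian $\hat H$ on $D_{s/2}$ such that $g=\id+h\mathsf X_{\hat H}+O(h^2)$, and such that $g$ is $O(e^{-c/h})$-close to the time-$h$ map of $\hat H$, for some $c>0$.
\end{theorem}

Finally, every neighbourhood of a KAM torus contains a set of positive measure made of quasi-periodic tori \citep{MG,EFK}.

\section{Reduction of the Hamiltonian}\label{sec:red}

\subsection{The frozen Hamiltonian}
Take $\Lambda=m$ and average $W$ over the fast rotation, with $X$ fixed. By rotation invariance the result is unchanged under $X\mapsto e^{\ii t}X$. It therefore reads
\[
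\text{const}+\sum_{i<j}m_im_jV(\theta_j-\theta_i)+W_2(\theta,X)+W_4(\theta,X)+O(|X|^6),
\]
with $W_k$ homogeneous of degree $k$ in $X$. We call $\sH_m+W_2+W_4$ the \emph{frozen Hamiltonian}. In it, $X$ is a parameter.

For equal masses, $W_k=\sum_{i<j}V_k(\theta_j-\theta_i;X_i,X_j)$, where $V_k$ is analytic for $0<\theta<2\pi$. The planar part of $V_2$ was computed by \citet{RP}.

\begin{lemma}[Close Encounters]\label{lem:pair}
The functions $V_k(\theta;X_1,X_2)$ extend meromorphically to $\theta=0$, and
\[
V_2=\frac{U_3}{\theta^3}+\frac{\im(5x_1\bar x_2-y_1\bar y_2)}{\theta^2}+O(\theta^{-1}),\qquad V_4=\frac{U_5}{\theta^5}+O(\theta^{-4}).
\]
Here $U_3$ and $U_5$ depend only on $(x,y)=X_2-X_1$:
\[
U_3=\frac{7|x|^2-|y|^2}2,\qquad
U_5=\frac{297|x|^4-180|x|^2|y|^2-102\re(x^2\bar y^2)+9|y|^4}{16}.
\]
\end{lemma}

\subsection{A fast pulse}\label{sec:pulse}
Let the masses be equal and $n\geq2$. Suppose that $\sH^{(n-1)}$ has a KAM torus $\cT'$ with frequency $\omega'$. Fix $\Delta_0>0$ such that all the gaps exceed $5\Delta_0$ on $\cT'$, and fix $P_0^*$ such that $\omega^0=(P_0^*,\omega')$ is Diophantine. Then
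\[
\sH^0(P,q)=\tfrac12P_0^2+\sH^{(n-1)}(P_1,\dots,P_{n-1},q_1,\dots,q_{n-1})
\]
has the KAM torus $\cT^0=(\{P_0^*\}\times\TT)\times\cT'$, with frequency $\omega^0$.

We now consider $n$ particles, one of which has a large velocity close to $v=1/h$. Away from encounters, we denote the fast particle by $(v+P_0,q_0)$ and the slow ones by $(P_k,q_k)$, $1\leq k\leq n-1$. Let $\Sigma_a$ be the section on which
\[
q_k=\theta_{a+k},\qquad q_0=q_1-\Delta_0 .
\]
Starting from $\Sigma_a$, body $a$ hits body $a+1$ and takes its place, then body $a+1$ hits body $a+2$, and so on. After $n-1$ encounters the pulse has made one \emph{turn}, and the orbit reaches $\Sigma_{a-1}$.

We allow the motion to be governed by the frozen Hamiltonian, with
\[
X=4h^2\xi
\]
(and $\xi=0$ if $n=2$). To keep track of the energy $E$ and of the time $t$ at the crossings, we use on each section the coordinates
\[
\tilde P_0=\frac{E-v^2/2}{v},\qquad \tilde q_0=q_0-vt\in\TT,\qquad \tilde P_1=P_1+P_0-\tilde P_0,
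\]
together with $q_1$ and $(P_k,q_k)_{k\geq2}$. A turn defines a transition map in these $2n$ variables.

\begin{lemma}[Return Map]\label{lem:return}
There are a complex neighbourhood $\mathcal D$ of $\cT^0$ and $\xi_0>0$ such that the following holds as $h\to0$, uniformly on $\mathcal D\times\{|\xi|\leq\xi_0\}$.
\begin{enumerate}
\item[(i)] The transition maps are holomorphic and equal to $\id+2\pi h\,\mathsf X_{\sH^0}+o(h)$, and a turn lasts $2\pi h+o(h)$. For $\xi=0$ they are all equal to one exact symplectic map $g$.
\item[(ii)] For $n\geq3$, the time integral $\Psi$ of $2W_2+4W_4$ over $n$ consecutive turns is holomorphic, and
\[
\Psi=2(n-1)h\;\xi\cdot\partial_\xi\sum_{j=1}^n\cA(\xi_{j+1}-\xi_j)+o(h),
\]
where $\cA=\frac43U_3+\frac{32}{35}(U_5-2U_3^2)+O(|\xi|^6)$ is holomorphic and independent of $h$.
\item[(iii)] Let the data be real and $\xi=0$. During a turn, up to $o(1)$, the set of positions consists of the fixed points $q_1,\dots,q_{n-1}$ and of one point which goes once round the circle. The momenta stay $o(1)$-close to $v+P_0,P_1,\dots,P_{n-1}$, except during a fraction $o(1)$ of the time. In each encounter, the gap stays below $16h^2$ for a time at least $ch^3$, with $c>0$ fixed.
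\end{enumerate}
\end{lemma}

\subsection{The semi-fast tori}
We say that a KAM torus of $\sH^{(n)}$ is an \emph{$\eta$-constellation} if it is invariant under $\sigma$ and has the two following properties.
\begin{enumerate}
\item[(a)] Every point of $\mathcal C_n$ is at distance less than $\eta$ from its projection, in the supremum norm.
\item[(b)] There are numbers $v_1,\dots,v_n$ at mutual distances at least $1$ such that, with probability greater than $1-\eta$ on the torus, $p$ is at distance less than $\eta$ from a permutation of $(v_1,\dots,v_n)$.
\end{enumerate}

\begin{theorem}[Semi-fast Tori]\label{th:ring}
Let $\cT'$ be an $\eta/2$-constellation for $n-1$ particles. Along a sequence $h\to0$, the map $g$ has a KAM torus $K$ with rotation vector $\alpha=2\pi h\omega^0$. On a fixed strip, $K$ converges to the parametrization of $\cT^0$, the frame of Theorem \ref{th:Kmap} and its inverse are bounded, and
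\begin{equation}\label{eq:unif}
S=O(h),\qquad\avg S^{-1}=O(h^{-1}),\qquad|e^{\ii k\cdot\alpha}-1|\geq\gamma h|k|^{-\tau}\quad(k\neq0),
\end{equation}
with $\gamma,\tau$ independent of $h$. The trajectories through $K$ fill a KAM torus $\cT_h$ of $\sH^{(n)}$, which is an $\eta$-constellation for small $h$.
\end{theorem}

The circle $\{p=1\}$ is an $\eta$-constellation for one particle, for every $\eta$. By induction, $\eta$-constellations exist for all $n$ and $\eta$.

\subsection{The normal frequencies and the secular twist}
From now on $n\geq3$. To remove the degeneracy due to rotations, we replace $H$ by
\begin{equation}\label{eq:Hprime}
H'=H-\eps f,\qquad f=\kappa_1\Big(C_3-\sum_jm_j\Big)^2+\kappa_2(|\mathbf C|-C_3)+\kappa_3(|\mathbf C|-C_3)^2,
\end{equation}
where the constants $\kappa_i$ will not depend on $\eps$ or $m$. The functions $H$ and $H'$ commute. By \eqref{eq:C}, $f$ does not depend on the mean longitudes. Its terms of degrees $2$ and $4$ in $X$, at $\Lambda=m$, are simply added to the frozen Hamiltonian.

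Take an equivariant chart $(I,\varphi)$ near a KAM torus of $\sH_m$, and give weight one to $I$ and to $|X|^2$. We average over $\varphi$ the terms of weights one and two, using generating functions of zero mean. The frozen Hamiltonian becomes, up to a constant and to terms of weight three,
\begin{equation}\label{eq:frozen}
\omega\cdot I+\tfrac12I\cdot QI+F_2(X)+I\cdot\Gamma(X)+F_4(X).
\end{equation}
Here $F_2$ and the components of $\Gamma$ are Hermitian forms, and $F_4$ is quartic.

For equal masses and a $\sigma$-invariant torus, these polynomials are invariant under $X\mapsto e^{\ii t}X$, under $y\mapsto-y$ and under the cyclic shift of $X$. Introduce the Fourier variables
\[
X_j=\frac1{\sqrt n}\sum_{k=0}^{n-1}(\hat x_k,\hat y_k)\,\zeta_k^{\,j},\qquad\zeta_k=e^{2\pi\ii k/n},
\]
and the $2n$ actions $J=(|\hat x_k|^2,|\hat y_k|^2)_k$. By symmetry, $F_2$ and $\Gamma$ are linear functions of $J$. We write
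\[
F_2=\sum_k\big(g_k|\hat x_k|^2+s_k|\hat y_k|^2\big).
\]
For a polynomial $F$, we denote by $[F]$ the sum of its monomials that depend on $J$ only.

\begin{theorem}[Secular Non-degeneracy]\label{th:sec}
For $h$ small enough in the sequence of Theorem \ref{th:ring}, the constants $\kappa_i$ can be chosen so that $\cT_h$ satisfies:
\begin{enumerate}
\item[(S1)] the $2n$ normal frequencies $g_k,s_k$ are distinct;
\item[(S2)] every monomial of $F_4$ which commutes with $F_2$ belongs to $[F_4]$;
\item[(S3)] the quadratic form $\frac12I\cdot QI+I\cdot\Gamma+[F_4]$ in $(I,J)$ is non-degenerate.
\end{enumerate}
\end{theorem}

\subsection{The normal form}
Let $\cT$ be a $\sigma$-invariant KAM torus of $\sH^{(n)}$ which satisfies (S1)--(S3). By Theorem \ref{th:K}, it continues to a KAM torus $\cT_m$ of $\sH_m$ with the same frequency $\omega$, for $m$ near $(1,\dots,1)$. Let $\check H$ be the Hamiltonian $H'$ rescaled as in \eqref{eq:scaled}.

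\begin{theorem}[Normal Form]\label{th:NF}
There is a neighbourhood $\cM$ of $(1,\dots,1)$ with the following property. For every $m\in\cM$, every integer $M\geq3$ and every small enough $\delta$, there is a real analytic symplectic map $\Upsilon$, defined on the complex $\delta^4$-neighbourhood of
\[
\{(I,J)\in\RR^n\times\RR^{2n}:\ |I/\delta-\hat I_*|\leq\delta,\ |J|\leq\delta\}\times\TT^{3n},
\]
such that
\[
\check H\circ\Upsilon=\mathrm{const}+\Big(\frac{c}{3\delta}+\omega\Big)\cdot I+\delta\,\Omega\cdot J+\delta^2\cN(I/\delta,J,\delta)+O(\delta^M).
\]
The vectors $c,\Omega,\hat I_*$ and the polynomial $\cN$ do not depend on $\delta$. The Hessian of $\cN$ in its first two arguments is invertible at $(\hat I_*,0,0)$. On the real image of $\Upsilon$, the point $(p,\theta)$ is $O(\delta)$-close to $\cT_m$, and $w$ is bounded uniformly in $m$.
\end{theorem}

\section{Application of KAM theory}\label{sec:KAM}

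We now prove Theorem \ref{th:main}. By Theorems \ref{th:ring} and \ref{th:sec}, there is an $\eta/4$-constellation $\cT$ which satisfies (S1)--(S3). Fix $m\in\cM$ and apply Theorem \ref{th:NF} with $M>5b$, where $b$ is the exponent of Theorem \ref{th:K} for $d=\tau=3n$.

The frequency map of the integrable part is a constant vector plus $(\delta\,\partial_{\hat I}\cN,\delta^2\partial_J\cN)$, where $\hat I=I/\delta$. It sends the ball $|\hat I-\hat I_*|,|J|\leq\delta/2$ onto a set which contains a ball of radius proportional to $\delta^3$. In the latter, the vectors $\nu$ that violate one of the conditions $|k\cdot\nu|\geq\delta^4|k|^{-3n}$ have relative measure $O(\delta)$. We choose a point whose frequency satisfies all of them. At this point, the inverse of the Hessian in $(I,J)$ is $O(\delta^{-2})$.

Theorem \ref{th:K} therefore applies for all small $\delta$, with $s=\delta^4$ and $L=\delta^{-5}$, and $H'$ has a KAM torus. Any neighbourhood of it contains a set of positive measure made of quasi-periodic tori of $H'$. Since $H$ is a first integral of $H'$, its flow preserves each of these tori and is linear on it.

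On these tori, $w$ is bounded and $(p,\theta)$ is $O(\delta)$-close to $\cT_m$. Property (i) follows from \eqref{eq:scale}.

For the other two properties, consider the flow of $\sH^{(n)}$ on $\cT$, modulo the fast rotation. It is minimal and uniquely ergodic. By (a), every difference $\theta_j-\theta_i$ with $i<j$ takes values below $\eta/2$ and above $2\pi-\eta/2$ on $\cT$. By (b) and the invariance under $\sigma$, each open set $\{|p_j-v_k|<\eta/4\}$ has probability greater than $(1-\eta/4)/n$. Hence there is $T_0$ such that every orbit segment of length $T_0$ takes these values and spends a fraction greater than $1/n-\eta/2$ of its time in each of these sets.

By \eqref{eq:scaled}, the momenta and the gaps of a true trajectory obey the equations of $\sH_m$ up to $O(\sqrt\delta)$. If $\cM$ and $\delta$ are small enough, every segment of length $T_0$ in the rescaled time is thus as close as we wish to a segment on $\cT$. Finally,
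\[
\frac{a_j-1}{\sqrt\eps}=-\frac{2p_j}{\sqrt3\,m_j}+O(\delta).
\]
This gives (ii) and (iii), with $c_k=-2v_k/\sqrt3$ and $T=T_0/\sqrt3$.

In the planar problem the proof is the same, with $y=0$ and $\kappa_2=\kappa_3=0$. The only point to check is (S3), and this is done at the end of Section \ref{sec:pfsec}. \qed

\section{Extensions, comments and prospects}\label{sec:comments}

Near equality of the masses is essential to our construction, since a pulse is partly reflected at an encounter between unequal masses. We do not know whether horseshoe constellations exist for arbitrary mass ratios. The neighbourhood $\cM$ does not depend on $\eps$, but the threshold $\eps_*$ depends on $m$ through the resonances of high order between the normal frequencies.

The result is not quantitative. The lanes come from an induction in which each velocity is much larger than the previous ones, and we estimate neither $\eps_*$ nor the measure of the tori. In particular, we do not claim that the numerical examples of \citet{Ray} lie on these tori.

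Theorem \ref{th:NF} uses only the symmetry of $\cT$ and the conditions (S1)--(S3). It would apply to other semi-fast tori, for instance to librations around Maxwell's ring, if these conditions could be checked there.

\appendix
\section{Proofs}\label{sec:proofs}

\subsection{Lemma \ref{lem:pair}: Close Encounters}
The term $\tilde{\mathbf r}_1\cdot\tilde{\mathbf r}_2$ is regular at $\theta=0$, so only $|\mathbf r_2-\mathbf r_1|^{-1}$ matters. For $a=m=1$, the horizontal position of a planet, seen as a complex number, and its height are
\[
e^{\ii\lambda}+\frac{\bar xe^{2\ii\lambda}-3x}{\sqrt2}+O(|X|^2)\qquad\text{and}\qquad\sqrt2\,\im(\bar ye^{\ii\lambda})+O(|X|^2).
\]
The quadratic terms of the horizontal position are $-(|x|^2+|y|^2/2)e^{\ii\lambda}$ plus multiples of $e^{-\ii\lambda}$ and $e^{3\ii\lambda}$.

Put $\theta=\lambda_2-\lambda_1$, $\phi=(\lambda_1+\lambda_2)/2$, $D=2\sin(\theta/2)$ and $(x,y)=X_2-X_1$. In the frame rotated by $\phi$, we have $\mathbf r_2-\mathbf r_1=(0,D,0)+\mathbf S$. With $\mu=\bar x_2e^{\ii\theta}-\bar x_1e^{-\ii\theta}$, the linear part of $\mathbf S$ is
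\begin{gather*}
S_1=\frac{\re\big((\mu-3\bar x)e^{\ii\phi}\big)}{\sqrt2},\qquad S_2=\frac{\im\big((\mu+3\bar x)e^{\ii\phi}\big)}{\sqrt2},\\
S_3=\sqrt2\,\im\big((\bar y_2e^{\ii\theta/2}-\bar y_1e^{-\ii\theta/2})e^{\ii\phi}\big).
\end{gather*}
The term of order $l$ in the Legendre expansion is a form of degree $l$ in $\mathbf S$ divided by $D^{l+1}$. Hence $V_k$ is meromorphic, with a pole of order at most $k+1$.

The quadratic part of the second component of $\mathbf S$ has average $O(D)$ over $\phi$. Therefore
\begin{align*}
V_2&=\frac{\avg{2S_2^2-S_1^2-S_3^2}}{2D^3}+O(D^{-1})\\
&=\frac{2|\mu+3\bar x|^2-|\mu-3\bar x|^2}{8D^3}-\frac{|\bar y_2e^{\ii\theta}-\bar y_1|^2}{2D^3}+O(D^{-1}).
\end{align*}
Up to $O(D^{-1})$, the coefficients of $|x_j|^2$, $x_1\bar x_2$, $|y_j|^2$ and $y_1\bar y_2$ are respectively
\[
\frac{10+18\cos\theta}{8D^3},\qquad-\frac{e^{2\ii\theta}+18e^{\ii\theta}+9}{8D^3},\qquad-\frac1{2D^3},\qquad\frac{e^{\ii\theta}}{2D^3}.
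\]
Expanding in $\theta$ gives the formula for $V_2$.

The leading coefficient of $V_4$ is
\[
U_5=\tfrac18\avg{8S_2^4-24S_2^2(S_1^2+S_3^2)+3(S_1^2+S_3^2)^2},
\]
evaluated at $\theta=0$, where $\mu=\bar x$. With $Z=\re(x^2\bar y^2)$, the averages are
\begin{gather*}
\avg{S_1^4}=\tfrac32|x|^4,\qquad\avg{S_2^4}=24|x|^4,\qquad\avg{S_1^2S_2^2}=2|x|^4,\qquad\avg{S_3^4}=\tfrac32|y|^4,\\
\avg{S_2^2S_3^2}=4|x|^2|y|^2+2Z,\qquad\avg{S_1^2S_3^2}=|x|^2|y|^2-\tfrac12Z .
\end{gather*}
This gives $U_5$. \qed

\subsection{Lemma \ref{lem:return}: Return Map}
Choose $\mathcal D$ bounded, connected and so thin that the gaps between slow particles have real part greater than $4\Delta_0$ and small imaginary part. Fix $0<\Delta<\Delta_0/2$. We cut a turn into \emph{encounters}, which begin and end when one gap equals $\Delta$, and \emph{flights} between them. Below, $O(\cdot)$ is uniform in $\Delta$ once $h$ is small enough in terms of $\Delta$, while $O_\Delta(\cdot)$ need not be.

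\smallskip\noindent\emph{Flights.}
We take $q_0$ as the independent variable, along a straight complex segment whose end point is given by the implicit function theorem. The potentials are holomorphic there, and the forces due to $W_2+W_4$ are $O_\Delta(h^4)$. Up to errors $O_\Delta(h^2)$, we have $dt/dq_0=h$ and, for $k\geq1$,
\begin{gather*}
\frac{d\tilde q_0}{dq_0}=hP_0,\qquad\frac{dq_k}{dq_0}=hP_k,\qquad
\frac{dP_0}{dq_0}=-h\sum_{l\geq1}V'(q_0-q_l),\\
\frac{dP_k}{dq_0}=-h\,\partial_{q_k}\sH^{(n-1)}+hV'(q_0-q_k).
\end{gather*}
With $q_k$ fixed at its initial value, the integral of $V'(q_0-q_k)\,dq_0$ over all the flights of a turn is $V(2\pi-\Delta)-V(\Delta)+O(\Delta)$. This is $O(\Delta)$, because $V(2\pi-\Delta)=V(\Delta)$. The flights therefore change $(P,\tilde q_0,q_1,\dots,q_{n-1})$ by
\[
2\pi h\,\mathsf X_{\sH^0}+O(\Delta h)+O_\Delta(h^2).
\]

\smallskip\noindent\emph{Encounters.}
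Let the bodies be $j$ and $j+1$. Put $r=\theta_{j+1}-\theta_j$, $u=(p_{j+1}-p_j)/2$ and $Y=p_j+p_{j+1}$, and let $V^\xi=V+V_2+V_4$ be their potential. As long as the pair stays away from the other bodies,
\[
\dot r=2u,\qquad\dot u=-\partial_rV^\xi+F,\qquad F=O(1),\qquad\dot Y=O(1).
\]
The energy $\mathcal E=u^2+V^\xi(r)$ satisfies $d\mathcal E=F\,dr$. At the entrance, $u=-u_0$ with $u_0=v/2+O(1)$.

We rescale by $r=4h^2\rho$, $u=\bar u/(2h)$ and $t=8h^3t'$. By Lemma \ref{lem:pair}, for $|\rho|\geq1/2$ and $|r|\leq\Delta$,
\[
4h^2V^\xi=U(\rho)+O(h^2),\qquad U(\rho)=\frac1\rho+\frac{U_3}{\rho^3}+\frac{U_5}{\rho^5},
\]
where $U_3$ and $U_5$ are evaluated at $\xi_{j+1}-\xi_j$.

On the two parts of the encounter where $16h^2\leq r\leq\Delta$, we take the real variable $r$ as the independent variable. If $\xi_0$ is small, then $|V^\xi|\leq v^2/8$ there, while $\mathcal E=v^2/4+O(v)$. So $u=\mp\sqrt{\mathcal E-V^\xi}$ is holomorphic in the data and of size $v$. The centre of the pair moves by less than $2\Delta$, so the pair does stay away from the other bodies.

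On the middle part, from $\rho=4$ back to $\rho=4$, the equations are a regular perturbation of
\begin{equation}\label{eq:bounce}
\frac{d\rho}{dt'}=2\bar u,\qquad\frac{d\bar u}{dt'}=-U'(\rho),\qquad\bar u^2+U=1 .
\end{equation}
For $\xi=0$ this is a real bounce at $\rho=1$, which crosses $\rho=4$ transversally. For small $\xi_0$ and $h$, this passage is thus holomorphic in the data, and its duration is of the exact order $h^3$.

The path followed by $r$ has length $O(\Delta)$, so $\mathcal E$ changes by $O(\Delta)$. At the exit, therefore, $u=u_0+O(\Delta h)$. On the outer parts $u^2=u_0^2+O(1/r)$, whence $1/u=\mp u_0^{-1}(1+O(h^2/r))$. The duration of the encounter is then
\[
\frac\Delta{u_0}+O(h^3\log v)=2\Delta h+O(\Delta h^2)+O(h^3\log v).
\]
Consequently $Y$ and the variables of the other bodies change by $O(\Delta h)$. The centre of the pair, whose velocity is $Y/2=v/2+O(1)$, advances by $\Delta+O(\Delta h)+O(h^2\log v)$.

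Thus, up to $O(\Delta h)+o(h)$, body $j$ leaves with the position and momentum that body $j+1$ had at the entrance, and body $j+1$ leaves with the momentum that body $j$ had. To the same accuracy, both $q_0$ and $vt$ increase by $2\Delta$. An encounter therefore changes $(P,\tilde q_0,q_1,\dots,q_{n-1})$ by $O(\Delta h)+o(h)$.

\smallskip\noindent\emph{Proof of (i) and (iii).}
The composed map is holomorphic, and for real data it is the true transition map. It is therefore independent of $\Delta$. Since $\Delta$ is arbitrary, the total error is $o(h)$. On the sections $\tilde P_0=P_0+O(h)$, so the passage to the variables $(\tilde P_0,\tilde P_1)$ is $O(h)$-close to the identity and alters the map by $O(h^2)$ only. The same description of the motion gives (iii).

For $\xi=0$, the transition maps coincide by the symmetry $\sigma$. On a section, the Poincar\'e--Cartan form is
\[
\sum_jp_j\,d\theta_j-E\,dt=\tilde P_0\,d\tilde q_0+\tilde P_1\,dq_1+\sum_{k\geq2}P_k\,dq_k+\Big(v\,dq_1-\frac{v^2}2dt\Big).
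\]
The flow preserves it up to the differential of the action. The last bracket is closed and $g$ is homotopic to the identity, so $g$ is exact symplectic.

\smallskip\noindent\emph{Proof of (ii).}
In one turn, all adjacent pairs but one have an encounter. In $n$ turns, each adjacent pair has $n-1$ of them. The flights, and the pairs not involved in an encounter, contribute $O_\Delta(h^5)$ to $\Psi$. For the pair involved, $4h^2(2V_2+4V_4)$ converges to $\xi\cdot\partial_\xi U$ and is $O(\rho^{-3})$. By dominated convergence, an encounter contributes
\[
2h\int\xi\cdot\partial_\xi U\,dt'+o(h),
\]
where the integral is taken along the complete solution of \eqref{eq:bounce}. This integral is a holomorphic function of $\xi$ alone.

For small real $\xi$, the function $U$ decreases on $\rho\geq1/2$. Let $\rho(z)$ be its inverse. The integral equals
\[
\int_{\rho(1)}^\infty\frac{\xi\cdot\partial_\xi U}{\sqrt{1-U}}\,d\rho=\xi\cdot\partial_\xi\cA,\qquad\cA=\int_0^1\Big(\rho(z)-\frac1z\Big)\frac{dz}{\sqrt{1-z}} .
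\]
Now $\rho(z)=z^{-1}+U_3z+(U_5-2U_3^2)z^3+O(|\xi|^6z^5)$. The integrals of $z$ and $z^3$ against $dz/\sqrt{1-z}$ are $4/3$ and $32/35$. \qed

\subsection{Theorem \ref{th:ring}: Semi-fast Tori}
\emph{Choice of $h$.} Let $\tau>n$ be a Diophantine exponent for $\omega^0$, and let $\gamma$ be small. We want $|hk\cdot\omega^0-l|\geq\gamma h|k|^{-\tau}$ for all $k\neq0$ and $l\in\ZZ$. For $l=0$ this holds. For $h\in[h_0,2h_0]$ and a given $k$, at most $O(h_0|k\cdot\omega^0|)$ nonzero integers $l$ are relevant. Each of them excludes an interval of length $O(\gamma h_0|k|^{-\tau}/|k\cdot\omega^0|)$. The total excluded length is $O(\gamma h_0^2)$. So suitable values of $h$ accumulate at $0$, and they satisfy the last estimate of \eqref{eq:unif}.

\smallskip\noindent\emph{The torus of the map.}
We work in a fixed chart near $\cT^0$, in which $\tilde q_0$ is the first angle. By Lemma \ref{lem:return}(i) and Theorem \ref{th:interp}, $g$ is exponentially close to the time-$2\pi h$ map of a Hamiltonian $\hat H=\sH^0+o(1)$, on a fixed complex domain. We apply Theorem \ref{th:K} with $L$ fixed. It gives a chart, converging to the initial one, in which $\hat H$ has the KAM torus $\{I=0\}$ with frequency $\omega^0$ and uniformly invertible twist.

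In this chart $g$ is still exact. It is exponentially close to a map of the form required in Theorem \ref{th:Kmap}, with $S_0=O(h)$ and $\avg{S_0}^{-1}=O(h^{-1})$. That theorem applies with $s$ fixed and $L=h^{-2}$. It gives $K$ and \eqref{eq:unif}.

\smallskip\noindent\emph{The torus of the flow.}
The map $g$ preserves $\tilde P_0$. Hence $K$ lies in one energy level and is invariant under the translations of $\tilde q_0$, which are shifts of time. Forgetting $\tilde q_0$, we obtain in each $\Sigma_a$ an isotropic torus of dimension $n-1$. A turn sends it to the corresponding torus of $\Sigma_{a-1}$, by the Diophantine rotation $2\pi h\omega'$.

The duration of $n$ turns is an analytic function on this torus, so it is cohomologous to a constant. The trajectories through these $n$ tori therefore fill an immersed Lagrangian torus $\cT_h$. Its flow is linear, with a frequency proportional to the Diophantine vector $(1,nh\omega')$. By construction, $\cT_h$ is invariant under $\sigma$.

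Consider a bounded solution of the variational equation along $\cT_h$. At the successive crossings, which are transverse, it determines bounded variations of the crossing point and of the crossing time. These form a bounded orbit of $Dg$. By \eqref{eq:crit} this orbit is tangent to $K$, so the solution is tangent to $\cT_h$. By \eqref{eq:crit} again, $\cT_h$ is a KAM torus.

\smallskip\noindent\emph{Properties (a) and (b).}
Given $\theta\in\mathcal C_n$, choose a point of $\cT'$ at distance less than $\eta/2$ from $(\theta_2,\dots,\theta_n)$, and a nearby point of $K$. By Lemma \ref{lem:return}(iii), during the next turn the configuration comes within $\eta/2+o(1)$ of a cyclic relabelling of $\theta$. The invariance under $\sigma$ gives (a). Property (b), with $v_n=v+P_0^*$, follows from the same lemma and from the convergence of $K$ to $\cT^0$. \qed

\subsection{Theorem \ref{th:sec}: Secular Non-degeneracy}\label{sec:pfsec}
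We first take $f=0$, and we restore $f$ in the last step.

\smallskip\noindent\emph{Step 1: the frequencies.}
We have $F_2=\avg{W_2}$, the average being taken on $\cT_h$. Let $A$ and $B$ be the averages of $(\theta_{j+1}-\theta_j)^{-3}$ and $(\theta_{j+1}-\theta_j)^{-2}$. By symmetry they do not depend on $j$.

By Lemma \ref{lem:return}(iii), $B$ is at least of order $h^{-4}\cdot h^3/h=h^{-2}$, so $B\to\infty$. By H\"older's inequality, $A\geq B^{3/2}$ and $\avg{(\theta_{j+1}-\theta_j)^{-1}}\leq\sqrt B$. Lemma \ref{lem:return}(iii) also shows that the sum of two consecutive gaps exceeds $\Delta_0$. Thus non-adjacent pairs contribute $O(1)$ to $F_2$, and no gap approaches $2\pi$. Lemma \ref{lem:pair} now gives
\begin{align*}
g_k&=7A(1-\re\zeta_k)-5B\im\zeta_k+O(\sqrt B),\\
s_k&=-A(1-\re\zeta_k)+B\im\zeta_k+O(\sqrt B).
\end{align*}

Since $A\gg B\gg\sqrt B$, for small $h$ an integer combination of order at most four can vanish only if its coefficients of $A$ and of $B$ both vanish. In particular the $g_k$ are distinct, the $s_k$ are distinct, and $g_k=s_l$ requires $k=l=0$.

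The symmetries allow only the following quartic monomials and their conjugates. We examine when they commute with $F_2$.
\begin{itemize}
\item $\hat x_i\hat x_j\bar{\hat x}_k\bar{\hat x}_l$ or $\hat y_i\hat y_j\bar{\hat y}_k\bar{\hat y}_l$, with $\zeta_i\zeta_j=\zeta_k\zeta_l$. A resonance gives $\zeta_i+\zeta_j=\zeta_k+\zeta_l$. The two pairs have the same sum and product, so $\{i,j\}=\{k,l\}$.
\item $\hat x_i\bar{\hat x}_j\hat y_k\bar{\hat y}_l$, with $\zeta_i\zeta_k=\zeta_j\zeta_l$, so that $|\zeta_i-\zeta_j|=|\zeta_k-\zeta_l|$. A resonance gives $\re(\zeta_k-\zeta_l)=7\re(\zeta_i-\zeta_j)$ and $\im(\zeta_k-\zeta_l)=5\im(\zeta_i-\zeta_j)$. Hence $i=j$ and $k=l$.
\item $\hat x_i\hat x_j\bar{\hat y}_k\bar{\hat y}_l$. The coefficient of $A$ is a sum of non-negative terms. A resonance forces $i=j=k=l=0$ and $g_0=s_0$.
\end{itemize}
So (S1) and (S2) hold, unless $g_0=s_0$.

\smallskip\noindent\emph{Step 2: the twist as an average.}
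Put
\[
\cL=F_4-\tfrac12\Gamma\cdot Q^{-1}\Gamma .
\]
Since $\Gamma$ is linear in $J$, the Schur complement formula shows that (S3) is equivalent to the non-degeneracy of $[\cL]$ as a quadratic form in $J$.

For fixed $h$ and small $X$, Theorem \ref{th:K} continues $\cT_h$ to a torus $\cT_{h,X}$ of the frozen Hamiltonian, with the same frequency and analytic in $X$. In the variables of \eqref{eq:frozen}, this torus lies at $I=-Q^{-1}\Gamma(X)+O(|X|^4)$. The normalizing transformation depends on $X$. Applying $X\cdot\partial_X$ to the Hamiltonian before or after it gives two functions that differ by a Poisson bracket with the Hamiltonian. This bracket has zero average on $\cT_{h,X}$. Hence
\begin{equation}\label{eq:euler}
\avg{2W_2+4W_4}_{\cT_{h,X}}=2F_2(X)+4\cL(X)+O(|X|^6).
\end{equation}

\smallskip\noindent\emph{Step 3: the limit $h\to0$.}
Let $X=4h^2\xi$, and let $G_\xi$ be the composition of $n$ consecutive transition maps, so that $G_0=g^n$. The trace of $\cT_{h,X}$ gives an invariant torus $K_\xi$ of $G_\xi$, analytic in $\xi$, with $K_0=K$. The rotation vector on the section and the mean duration $T_h=2\pi nh(1+o(1))$ of $n$ turns are determined by the frequency of the flow. They do not depend on $\xi$. Therefore $G_\xi\circ K_\xi=K_\xi(\cdot+n\alpha)$, and the left side of \eqref{eq:euler} equals
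\begin{equation}\label{eq:Psi}
T_h^{-1}\avg{\Psi(K_\xi(\cdot),\xi)}.
\end{equation}

We claim that, for a suitable choice of the origin of the angles, each Taylor coefficient $K_\mu$ of $K_\xi$ at $\xi=0$ is bounded uniformly in $h$, on a strip independent of $h$. We argue by induction on $|\mu|$. The coefficient solves
\[
DG_0(K)K_\mu-K_\mu(\cdot+n\alpha)=R_\mu,
\]
where $R_\mu$ is a polynomial in the previous coefficients, each term of which contains a derivative of $G_\xi-\id$. By Lemma \ref{lem:return}(i) and Cauchy's inequalities, $R_\mu=O(h)$. Let $(u_1,u_2)$ be the components of $K_\mu$ in the frame along $K$. The equation becomes
\[
u_2-u_2(\cdot+n\alpha)=O(h),\qquad u_1-u_1(\cdot+n\alpha)+S_nu_2=O(h),
\]
with $S_n=\sum_{j=0}^{n-1}S(\cdot+j\alpha)$. We use \eqref{eq:unif}, reducing the strip slightly each time. The first equation bounds $u_2-\avg{u_2}$. The average of the second bounds $\avg{u_2}$, and the second then bounds $u_1-\avg{u_1}$. Finally $\avg{u_1}$ is made zero by a translation of the angles of order $\xi^\mu$. This proves the claim.

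By Lemma \ref{lem:return}(ii), $\Psi/T_h$ converges, on a fixed complex domain, to a function of $\xi$ alone. Its derivatives converge as well. By the claim, the Taylor coefficients of \eqref{eq:Psi} converge to those of this limit. Comparing the quartic terms with \eqref{eq:euler}, we find
\begin{equation}\label{eq:limit}
256\,h^8\cL(\xi)\longrightarrow\frac{32(n-1)}{35\pi n}\sum_{j=1}^n(U_5-2U_3^2)(\xi_{j+1}-\xi_j).
\end{equation}

\smallskip\noindent\emph{Step 4: the limiting form.}
By Lemma \ref{lem:pair},
\[
16\,(U_5-2U_3^2)=-95|x|^4-68|x|^2|y|^2-102\re(x^2\bar y^2)+|y|^4 .
\]
For $1\leq k\leq n-1$, put $\mathsf a_k=|\zeta_k-1|^2|\hat x_k|^2$ and $\mathsf b_k=|\zeta_k-1|^2|\hat y_k|^2$. Let $\mathsf a=\sum\mathsf a_k$ and $\mathsf b=\sum\mathsf b_k$. The term $\re(x^2\bar y^2)$ has no part depending on $J$ only. So \eqref{eq:limit} shows that $h^8[\cL]$ converges to a positive multiple of
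\[
\mathcal B=-95\Big(2\mathsf a^2-\sum_k\mathsf a_k^2\Big)-68\,\mathsf a\mathsf b+\Big(2\mathsf b^2-\sum_k\mathsf b_k^2\Big).
\]
The subspace $\{\mathsf a=\mathsf b=0\}$ and the plane where $\mathsf a_k$ and $\mathsf b_k$ do not depend on $k$ are complementary and $\mathcal B$-orthogonal. On the first, $\mathcal B=95\sum\mathsf a_k^2-\sum\mathsf b_k^2$. On the second, with $\beta=2-1/(n-1)$, we have
\[
\mathcal B=-95\beta\,\mathsf a^2-68\,\mathsf a\mathsf b+\beta\,\mathsf b^2,
\]
whose determinant is $-95\beta^2-34^2<0$. Thus $\mathcal B$ is non-degenerate in the $2n-2$ actions with $k\neq0$.

\smallskip\noindent\emph{Step 5: the first integrals.}
At $\Lambda=(1,\dots,1)$, \eqref{eq:C} gives $C_3-n=-|X|^2$ and $|\mathbf C|-C_3=|\hat y_0|^2+O(|X|^4)$. Take first $\kappa_1=\kappa_3=h^{-8}$ and $\kappa_2=0$. Then $h^8[\cL]$ converges to
\[
\mathrm{const}\cdot\mathcal B+|X|^4+|\hat y_0|^4 .
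\]
The functions $\mathsf a_k$, $\mathsf b_k$, $|X|^2$ and $|\hat y_0|^2$ are linear coordinates on the space of the $J$. This form is therefore non-degenerate, and (S3) holds for small $h$.

We fix such an $h$. A nonzero $\kappa_2$ replaces $s_0$ by $s_0+\kappa_2$ and changes $F_4$ by $O(\kappa_2)$, without breaking the symmetries. For a sufficiently small nonzero value, it ensures $g_0\neq s_0$, while preserving (S3) and the finitely many non-resonance conditions of Step 1.

In the planar problem, the limiting form is a positive multiple of $-95(2\mathsf a^2-\sum\mathsf a_k^2)$, plus $|x|^4$. It is non-degenerate for the same reasons. \qed

\subsection{Theorem \ref{th:NF}: Normal Form}
We perform four normalizations. Each is a finite composition of Lie transforms, pushed to an order that depends on $M$. The generating functions are polynomial in the small variables, so that the remainders are estimated by Taylor's formula. The parameters $m$ and $M$ are fixed before $\delta$ tends to zero.

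\smallskip\noindent\emph{First averaging.}
Apart from $(3\delta)^{-1}\sum p_j$, the Hamiltonian $\check H$ is analytic in $(\delta,p,\theta,X)$. Its expansion thus consists of terms $\delta^{l+k/2}R(p,\theta,w)$, where $R$ is homogeneous of degree $k$ in $w$ and $l\geq0$ is an integer. We call $l$ the \emph{defect} of the term. Defects add under the Poisson bracket in $(p,\theta)$. Under the bracket in $w$, they add and increase by one.

We average over the fast rotation. Because of the factor $(3\delta)^{-1}$, all the generating functions have positive defect. So the part of defect zero of the result is the plain average. Up to degree four in $X$, this is the frozen Hamiltonian, including the terms of $f$.

The generating functions commute with $C_3$. The normal form then commutes with both $\sum p_j$ and $C_3$, hence with $|w|^2$. It is therefore even in $w$, and contains only integer powers of $\delta$.

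\smallskip\noindent\emph{Second averaging.}
Take an equivariant chart $(I,\varphi)$ near $\cT_m$, continuous in $m$. In it, $\sum p_j=\mathrm{const}+c\cdot I$ with $c\in\ZZ^n$. Give weight one to $\delta$ and to $I$. Since $\omega$ is Diophantine, we can remove $\varphi$ weight by weight. The generating functions are analytic in $\varphi$ and polynomial in $(\delta,I,w)$. They commute with $c\cdot I$ and with $|w|^2$.

On the terms of defect zero, this is exactly the computation that led to \eqref{eq:frozen}. Setting $I=\delta\hat I$, we obtain, up to a constant and to the remainder,
\[
\Big(\frac c{3\delta}+\omega\Big)\cdot I+\delta F_2(w)+\delta^2\Big(\tfrac12\hat I\cdot Q\hat I+\hat I\cdot(\Gamma(w)+\ell)+\tilde F_2(w)+F_4(w)\Big)+O(\delta^3).
\]
The constant vector $\ell$ and the Hermitian form $\tilde F_2$ come from the terms of positive defect. The $O(\delta^3)$ terms are polynomial in $(\delta,\hat I,w)$. All the coefficients displayed are continuous in $m$.

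\smallskip\noindent\emph{Secular averaging.}
By (S1), for $m$ near $(1,\dots,1)$ the form $F_2$ has a simple spectrum. We diagonalize it in a unitary basis close to the Fourier basis. Let $\mathbb G$ be the torus of rotations of $w$ which is the closure of the flow of $F_2$.

Order by order in $\delta$, we remove the monomials in $w$ that do not commute with $F_2$. At each order they are finite in number, so no arithmetic condition is needed. The normal form becomes
\begin{equation}\label{eq:third}
\Big(\frac c{3\delta}+\omega\Big)\cdot I+\delta F_2(w)+\delta^2\big(\cG_m(\hat I,w)+O(\delta)\big).
\end{equation}
The last bracket is a $\mathbb G$-invariant polynomial in $(\delta,\hat I,w)$, and $\cG_m$ is the $\mathbb G$-average of the previous coefficient of $\delta^2$.

Since the spectrum is simple, the averages of $\Gamma$ and $\tilde F_2$ are their diagonal parts. A quartic monomial which is non-resonant for equal masses remains so for nearby $m$. By (S2), the other monomials either depend on the actions only, or have coefficients that tend to zero as $m\to(1,\dots,1)$. Hence $\cG_m$ converges to a polynomial of degree two in $\hat I$ and the actions. The Hessian of this polynomial is invertible by (S3).

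\smallskip\noindent\emph{Normalization near a secular torus.}
Regard $\cG_m$ as an auxiliary Hamiltonian with $3n$ degrees of freedom, by adding angles conjugate to $\hat I$. For the limiting polynomial, choose a point where all the actions of $w$ are positive and where the gradient is Diophantine. By Theorem \ref{th:K}, $\cG_m$ has a nearby KAM torus for all $m$ in a neighbourhood $\cM$ of $(1,\dots,1)$.

The functions $\hat I$ and $F_2$ are first integrals of $\cG_m$. So $\hat I$ takes a constant value $\hat I_*$ on this torus, and its projection on the space of the $w$ is a $\mathbb G$-invariant quasi-periodic torus of $\cG_m(\hat I_*,\cdot)$. Let $(J,\psi)$ now denote a $\mathbb G$-equivariant chart near this projection. In this chart $F_2=\mathrm{const}+\Omega\cdot J$.

We remove $\psi$ from the last bracket of \eqref{eq:third}, order by order in $(\delta,\hat I-\hat I_*,J)$. This is Birkhoff's normalization near a Diophantine torus, with parameters $\delta$ and $\hat I$. The generating functions $\chi$ are $\mathbb G$-invariant and independent of $\varphi$, so they leave the first two terms of \eqref{eq:third} unchanged. The result is a polynomial $\cN(\hat I,J,\delta)$, plus a remainder which is $O(\delta^M)$ when $\hat I-\hat I_*$ and $J$ are $O(\delta)$.

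For $\delta=0$, this is a Birkhoff normal form of the auxiliary Hamiltonian at its KAM torus. The Hessian of $\cN$ at $(\hat I_*,0,0)$ is therefore the twist of that torus, and it is invertible.

\smallskip\noindent\emph{The domains.}
In the true variables, the last transformations fix $I$ and shift $\varphi$ by integrals of $\delta^{-1}\partial_{\hat I}\chi$. These shifts are large, but they are real on real points and their derivatives are $O(\delta^{-2})$. The complex $\delta^4$-neighbourhood in the statement is thus sent to points whose imaginary parts are $O(\delta^2)$.

The transformations of the three previous steps have bounded derivatives in $(\hat I,\varphi,w)$. The composed map $\Upsilon$ therefore stays in the fixed domains where the remainders are $O(\delta^M)$. On its real image $I=O(\delta)$, and $w$ remains in a bounded set independent of $m$. \qed

\end{document}
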